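\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\e}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\rap}{\mathrm{RapDec}}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title[Sharp local smoothing]{Sharp local smoothing estimates for fractional Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the local smoothing conjecture for fractional Schr\"odinger equations in every dimension and for every $\alpha\in(0,1)\cup(1,\infty)$. The estimate at the critical exponent holds for all smooth dispersion relations, with no assumption on curvature or signature.
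\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge2$ and $\alpha>0$, and write $d=n-1$. The fractional Schr\"odinger equation $i\partial_tu+(-\Delta)^{\alpha/2}u=0$ with initial data $g\in\mathcal S(\R^d)$ has the solution
\[
e^{it(-\Delta)^{\alpha/2}}g(x)=(2\pi)^{-d}\int_{\R^d}\widehat g(\xi)\,e^{i(x\cdot\xi+t|\xi|^\alpha)}\,d\xi .
\]
Let $W^{\beta,p}$ be the Bessel potential space, and put
\[
p_c=\frac{2n}{n-1},\qquad \beta_c=\alpha\Big(d\Big(\frac12-\frac1p\Big)-\frac1p\Big).
\]
For $\alpha\ne1$ and $p\geq2$, the sharp fixed time estimate in $L^p$ loses $\alpha d(\frac12-\frac1p)$ derivatives \cite{Miy}. One expects to recover $\alpha/p$ of them by integrating in time.

\begin{conjecture}[Local smoothing conjecture, see \cite{RS,GOW}]\label{conj}
Let $\alpha\in(0,1)\cup(1,\infty)$. If $p_c<p<\infty$ and $\beta>\beta_c$, then
\begin{equation}\label{LS}
\big\|e^{it(-\Delta)^{\alpha/2}}g\big\|_{L^p(\R^{d}\times[0,1])}\lesssim\|g\|_{W^{\beta,p}(\R^{d})}.
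\end{equation}
\end{conjecture}

We prove this conjecture.

\begin{theorem}\label{thmfrac}
Conjecture \ref{conj} is true for all $n\ge2$ and all $\alpha\in(0,1)\cup(1,\infty)$. For $2\le p\le p_c$, the estimate \eqref{LS} holds with every $\beta>0$.
\end{theorem}

The form of the symbol $|\xi|^\alpha$ plays no role. For a real function $\phi\in C^\infty(\R^d)$ and $\chi\in C_c^\infty(\R^d)$, set
\[
S_tg(x)=(2\pi)^{-d}\int_{\R^d}e^{i(x\cdot\xi+t\phi(\xi))}\chi(\xi)\widehat g(\xi)\,d\xi .
\]

\begin{theorem}\label{thmmain}
Let $p=p_c$. For every such $\phi$ and $\chi$, every $\e>0$ and every $R\ge2$,
\begin{equation}\label{main}
\|S_tg\|_{L^p(\R^d\times[0,R])}\le C_{\phi,\chi,\e}\,R^{\frac1p+\e}\|g\|_{L^p(\R^d)}.
\end{equation}
If $\phi$ is a polynomial, then $R^\e$ can be replaced by a power of $\log R$.
\end{theorem}

If $\det\nabla^2\phi\neq0$ at a point where $\chi\ne0$, then a solution focusing at time $R/2$ shows that \eqref{main} fails for $p>p_c$. We do not treat the endpoint $\beta=\beta_c$. Nor do we reach the larger exponents expected for degenerate symbols such as $|\xi|$.

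Rogers \cite{Rog} deduced the case $\alpha=2$ of the conjecture from the restriction conjecture for the paraboloid. For other $\alpha$, partial ranges of $p$ were obtained in \cite{RS,GRY,GMZ,GOW}. Gan, Oh and Wu \cite{GOW} reached the exponents of the polynomial method for $\alpha>1$. For $\alpha<1$ they treated $n=3$ and $p\ge13/4$. In 2026, OpenAI \cite{OAI} proved Sogge's local smoothing conjecture for the wave equation in all dimensions, and with it the restriction conjecture for the sphere and the paraboloid; see \cite{Wang,Chung}. This settles $\alpha=2$.

When $\alpha<1$ and $n\geq3$, the Hessian of $|\xi|^\alpha$ is indefinite, and less is known. In $\R^3$, the extension estimate for $p>22/7$ is due to Demeter and Wu \cite{DW} for the hyperbolic paraboloid, and to Guo, Liu and Xi \cite{GLX} for general negatively curved surfaces. Temur \cite{Tem} has recently reached $p>3$ for the hyperbolic paraboloid. We know of no earlier proof of Conjecture \ref{conj} for any $\alpha<1$ and $n\ge3$.

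Our proof has two steps. We first majorize a given weight by a function which is plurisuperharmonic in $n$ quaternionic variables, by solving a Monge--Amp\`ere equation. The idea of bringing a determinant equation for the quaternionic Hessian to local smoothing is due to OpenAI \cite{OAI}. We know that work only through the descriptions in \cite{Wang,Chung}. We use no statement from it, and we claim no novelty for the idea behind this step.

The second step is the main one. It is a weighted $L^2$ inequality for these majorants, valid for every polynomial dispersion relation (Theorem \ref{thmweighted}). We lift the solution to a closed differential form, and use the weight to define a metric on forms. The inequality then follows from the $L^2$ method of complex analysis. The dispersion relation enters only through a twist of the differentials which contributes no curvature, so its signature is irrelevant. Wave packets and induction on scales are not used. The tools we adapt are the Akizuki--Nakano identity \cite{AN}, whose hypercomplex version is due to Verbitsky \cite{Ver}, the Donnelly--Fefferman estimate \cite{DF} as proved by Berndtsson and Charpentier \cite{BC}, and Witten's deformation \cite{Wit}. A quaternionic Kelvin transform takes the place of the pseudo-conformal transformation in \cite{Rog,GOW}.

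\medskip

\noindent{\bf Organization of the paper.} Section 2 reduces our theorems to two statements about weights. Section 3 proves the first, the existence of the majorant. Section 4 contains the $L^2$ estimate for forms, and Section 5 uses it to prove the second, the weighted inequality. The appendix records a square function estimate that follows in the same way.

\medskip

\noindent{\bf Notation.}
\begin{itemize}
\item We put $\jp x=(1+|x|^2)^{1/2}$. For $z,k\in\C^d$, the product $z\cdot k=\sum z_lk_l$ is bilinear. Integrals over $\C^d$ and $\HH^n$ use Lebesgue measure.
\item A quantity is $\rap(R)$ if it is $O_M(R^{-M})$ for every $M$. The letter $M$ always denotes an exponent that can be taken as large as we wish.
\end{itemize}

\section{Preliminaries}

\subsection{Some reductions}\label{secred}

\begin{proof}[Proof of Theorem \ref{thmfrac}, assuming Theorem \ref{thmmain}]
Let $\chi$ be a Littlewood--Paley cutoff to $|\xi|\sim1$, and let $\phi=|\xi|^\alpha$ on its support. For $|t|\le R$, the kernel of $S_t$ has $L^2$ norm $O(1)$ and decays rapidly outside a ball of radius $O(R)$. So its $L^1$ norm is $O(R^{d/2})$. Interpolating \eqref{main} with this $L^\infty$ bound, and with Plancherel's theorem, gives
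\[
R^{-1/p}\|S_tg\|_{L^p(\R^d\times[0,R])}\lesssim R^{\max(\beta_c/\alpha,\,0)+\e}\|g\|_p,\qquad 2\le p<\infty .
\]
With $R=2^{j\alpha}$, this rescales to \eqref{LS} for the part of $g$ with frequency $\sim2^j$, with the factor $2^{j(\max(\beta_c,0)+\alpha\e)}$. We sum over $j\geq1$. The low frequencies are harmless, since a smooth truncation of $|\xi|^\alpha$ is the Fourier transform of an $L^1$ function.
\end{proof}

We will work with complex space and complex time. Let $\phi$ be a complex polynomial on $\C^d$ and $\chi\in C_c^\infty(\C^d)$. With $\widehat f(k)=\int e^{-i\re(z\cdot k)}f(z)\,dz$, define
\[
T_tf(z)=(2\pi)^{-2d}\int_{\C^d}e^{i\re(z\cdot k+t\phi(k))}\chi(k)\widehat f(k)\,dk,\qquad (t,z)\in\C\times\C^d .
\]
All constants in estimates for $T_t$ depend only on $d$, on $\chi$, and on upper bounds for the degree and the coefficients of $\phi$.

\begin{proposition}\label{propcx}
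For $p=p_c$ and $R\ge2$,
\[
\int_{|t|\le R}\|T_tf\|_{L^p(\C^d)}^p\,dt\lesssim R^2(\log R)^C\|f\|_{L^p(\C^d)}^p .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thmmain}, assuming Proposition \ref{propcx}]
Suppose first that $\phi$ is a real polynomial. Extend $\chi$ to a function in $C_c^\infty(\C^d)$. We follow de Leeuw \cite{dL}. For $g,g_1\in\mathcal S(\R^d)$, put $f_A(x+ix')=g(x)g_1(x'/A)$. The kernel of $T_t$ is a Schwartz function, and $\re(t\phi(k))=(\re t)\phi(k)$ for real $k$. Hence
\[
T_tf_A(x+iAx')\longrightarrow g_1(x')\,S_{\re t}\,g(x)\qquad\text{as }A\to\infty .
\]
By Fatou's lemma, $\int_{|t|\le R}\|S_{\re t}g\|_p^p\,dt\lesssim R^2(\log R)^C\|g\|_p^p$. Integrating out $\operatorname{Im}t$ gives \eqref{main} with a logarithmic loss.

Now let $\phi$ be smooth, and put $r=R^{-\e}$. Write $\chi$ as a sum of $O(r^{-d})$ bump functions $\chi_j$ adapted to balls of radius $r$. Let $\phi_j$ be the Taylor polynomial of $\phi$ of degree $\lceil1/\e\rceil$ at the center of the $j$th ball. For $|t|\le R$, the function $e^{it(\phi-\phi_j)}\chi_j$ is again a bump function adapted to that ball. So its kernel is $O(r^d\jp{rx}^{-d-1})$. We apply the polynomial case to each $\phi_j$, with a fixed cutoff equal to $1$ on the support of $\chi$. Summing in $j$ costs $O(R^{d\e})$.
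\end{proof}

\subsection{The quaternionic Hessian}\label{secH}

Let $m\ge1$, and identify $(\zeta,\mu)\in\C^m\times\C^m$ with $q=\zeta+\mu j\in\HH^m$. By a \emph{form} we mean a complex differential form in the variables $\mu$ whose coefficients depend on $q$. Its degree is at most $2m$. Define
\begin{equation}\label{defD}
D=\sum_l\big(d\mu_l\,\partial_{\mu_l}+d\bar\mu_l\,\partial_{\bar\zeta_l}\big),\qquad
D'=\sum_l\big(d\mu_l\,\partial_{\zeta_l}-d\bar\mu_l\,\partial_{\bar\mu_l}\big).
\end{equation}
The derivatives act on the coefficients, and the $1$-forms act by exterior multiplication on the left. Both operators obey the graded Leibniz rule, and $D^2=D'^2=DD'+D'D=0$.

Let $J$ be the antilinear automorphism of the algebra of forms with $Jd\bar\mu_l=d\mu_l$ and $Jd\mu_l=-d\bar\mu_l$. Then $JDJ^{-1}=D'$ and $JD'J^{-1}=-D$. Put $\om_0=\sum_ld\bar\mu_l\wedge d\mu_l$. The integral of a top form $a\,\om_0^m/m!$ means $\int a\,dq$.

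The $2$-forms $\om$ with $J\om=\om$ correspond to quaternionic Hermitian matrices. We recall the linear algebra we need; see \cite{Ale,AV}. By the spectral theorem, at each point there are $1$-forms $e_1,\dots,e_m$ and real numbers $\lambda_l$ with
\[
\om_0=\sum_le_l\wedge Je_l,\qquad \om=\sum_l\lambda_l\,e_l\wedge Je_l .
\]
We write $\om\ge0$, or $\om>0$, if all $\lambda_l$ are nonnegative, or positive. The forms $\om\geq0$ are the sums of forms $e\wedge Je$. A product of $m$ of them is a nonnegative multiple of $\om_0^m$.

If $\om>0$, we write $\om=\sum e_l\wedge Je_l$ in a suitable basis, and declare the monomials in the $e_l$ and $Je_l$ to be orthonormal. This defines a pointwise norm $|\cdot|_\om$. We write $|\cdot|$ for $|\cdot|_{\om_0}$. For a $1$-form $e$ and a $k$-form $\gamma$,
\begin{align}
e\wedge Je\le\om\quad&\Longrightarrow\quad|e|_\om\le1,\label{grad}\\
c_1\om_0\le\om\le c_2\om_0\quad&\Longrightarrow\quad|\gamma|_\om^2\,\om^m\le c_1^{-k}c_2^m\,|\gamma|^2\,\om_0^m .\label{compare}
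\end{align}

The \emph{quaternionic Hessian} of a real function $a$ is $Ha=DD'a$. The associated quadratic form takes $X\in\HH^m$ to one quarter of the Laplacian of $s\mapsto a(q+Xs)$, $s\in\HH$. So $Ha\ge0$ means that $a$ is plurisubharmonic in the quaternionic sense. The sum of the eigenvalues of $Ha$ is $\frac14\Delta a$. Their product is a constant multiple of the Moore determinant used in \cite{Ale}. If $a$ depends only on $(\zeta_l,\mu_l)$, then $Ha=\frac14\Delta a\,d\bar\mu_l\wedge d\mu_l$. If $a$ depends only on $\mu$, then $Ha$ is its complex Hessian. In particular,
\begin{equation}\label{Hlog}
H\log\jp\mu^2\ge\jp\mu^{-4}\om_0 .
\end{equation}

\subsection{Two statements about weights}

On $\HH^n$ we use the coordinates $\zeta=(t,z)$ and $\mu=(b,\nu)$ in $\C\times\C^d$, and we put $\tau=(t,b)$. Space-time is the subspace $\mu=0$. Fix a smooth, radial, radially nonincreasing probability density $\rho$ supported in the unit ball of $\HH^n$. From now on $R$ is large.

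\begin{definition}
An \emph{$R$-weight} is a function $V=V_1*\rho$ on $\{|q|\le R^2\}\subset\HH^n$, where $V_1$ is smooth and positive on $\{|q|<10R^2\}$ and $HV_1\le0$. We abbreviate $V(\zeta,0)$ to $V(\zeta)$ or $V(t,z)$.
\end{definition}

An $R$-weight satisfies $HV\le0$. Since $V_1$ is superharmonic, $V(q')$ is at least the average of $V_1$ over the ball of center $q'$ and radius $1+|q-q'|$. Therefore
\begin{equation}\label{temper}
V(q)+|\nabla V(q)|+|\nabla^2V(q)|\lesssim\jp{q-q'}^{4n}\,V(q')\qquad(|q|,|q'|\le R^2).
\end{equation}
Let $Q_R=\{(t,z):2\le|t|\le R,\ |z|\le R^{3/2}\}$.

\begin{theorem}\label{thmweight}
Let $w\ge0$ be a nonzero function in $L^n(\C^n)$ supported in $Q_R$. There is an $R$-weight $V$ such that
\begin{gather}
V(\zeta)\gtrsim\int_{|\zeta'-\zeta|\le1}w(\zeta')\,d\zeta'\qquad(|\zeta|\le R^2),\label{major}\\
\int_{|z|\le R^2}V(0,z)^n\,dz\lesssim(\log R)^d\int w(t,z)^n\,\frac{dt\,dz}{|t|^2}.\label{trace}
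\end{gather}
\end{theorem}

\begin{theorem}\label{thmweighted}
Let $V$ be an $R$-weight, and let $f\in L^2(\C^d)$ be supported in $|z|\le R$. Then
\[
\int_{Q_R}|T_tf(z)|^2\,V(t,z)\,\frac{dt\,dz}{|t|^2}\lesssim(\log R)^C\int|f(z)|^2\,V(0,z)\,dz .
\]
\end{theorem}

\begin{proof}[Proof of Proposition \ref{propcx}, assuming Theorems \ref{thmweight} and \ref{thmweighted}]
Bounded times are trivial. By dyadic decomposition, it suffices to treat $R/4\le|t|\le R/2$ with $R$ large. For $|t|\leq R$ the kernel of $T_t$ is $O(|z|^{-M})$ when $|z|\ge CR$. By translation invariance, we may therefore assume that $f$ is supported in $|z|\le R$, and estimate $u(t,z)=T_tf(z)$ only for $|z|\le R^{3/2}$.

Note that $\frac2p+\frac1n=1$. Let $w\ge0$ be supported in this region with $\|w\|_n=1$, and let $V$ be given by Theorem \ref{thmweight}. If $|t-t'|\le1$, then $u(t,\cdot)$ is the convolution of $u(t',\cdot)$ with a kernel that is $O(\jp z^{-M})$. Using Cauchy--Schwarz and averaging in $t'$, we get
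\[
\int|u|^2w\lesssim\int_{R/8\le|t|\le R}|u|^2\,\big(w*\jp\cdot^{-M}\big).
\]
The part $|z|>R^{3/2}$ contributes $\rap(R)\|f\|_p^2$. On $Q_R$ we have $w*\jp\cdot^{-M}\lesssim V$, by \eqref{major} and \eqref{temper}. Theorem \ref{thmweighted}, H\"older's inequality and \eqref{trace} now give
\[
\int|u|^2w\lesssim R^2(\log R)^C\,R^{-2/n}\|f\|_p^2=R^{4/p}(\log R)^C\|f\|_p^2 .
\]
We take the supremum over $w$.
\end{proof}

\section{Construction of the weight}

In this section we prove Theorem \ref{thmweight}. Here $m=n$, and $B$ is the ball $\{|q|<10R^2\}$ in $\HH^n$. We use the following existence theorem.

\begin{theorem}[Alesker \cite{Ale}; see also \cite{Zhu}]\label{alesker}
Let $F\in C^\infty(\overline B)$ be positive. There is a real function $U\in C^\infty(\overline B)$ with $HU\ge0$, $(HU)^n=F\,\om_0^n$, and $U=0$ on $\partial B$.
\end{theorem}

We also need a form of Green's inequality.

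\begin{lemma}\label{green}
Let $\Xi$ be a product of $n-1$ Hessians of plurisubharmonic functions in $C^\infty(\overline B)$. Let $a_1,a_2\in C^\infty(\overline B)$, with $a_1\ge0$, $a_2\le0$, and $a_2=0$ on $\partial B$. Then
\[
\int_Ba_2\,Ha_1\wedge\Xi\le\int_Ba_1\,Ha_2\wedge\Xi .
\]
\end{lemma}

\begin{proof}
Since $D\Xi=D'\Xi=0$,
\[
(a_1Ha_2-a_2Ha_1)\wedge\Xi=D(a_1D'a_2\wedge\Xi)+D'(a_2Da_1\wedge\Xi).
\]
We apply the divergence theorem. The second term contributes nothing. The first gives the integral over $\partial B$ of $a_1(\partial_ra_2)\,D|q|\wedge D'|q|\wedge\Xi$. This is nonnegative, because $\partial_ra_2\ge0$ and $D'|q|=JD|q|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmweight}]
Let $\vartheta\ge0$ be a smooth compactly supported function on $\C^n$ which equals $1$ on the ball of radius $2$. Apply Theorem \ref{alesker} with
\[
F(\zeta,\mu)=(w*\vartheta)(\zeta)^n\,\vartheta(\mu)+\e_0 .
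\]
We choose $\e_0>0$ so small that
\begin{equation}\label{mass}
\int_B\jp\tau^{-2}F\lesssim\int w^n\,\frac{dt\,dz}{|t|^2}.
\end{equation}
By the maximum principle, $V_1=-U$ is positive in $B$. Put $V=V_1*\rho$.

Fix $\zeta$, and let $A$ be the right side of \eqref{major}. On the unit ball about $q_0=(\zeta,0)$, the inequality of arithmetic and geometric means gives $\Delta U\gtrsim F^{1/n}\ge A$. By the maximum principle, $V_1\gtrsim A(1-|q-q_0|^2)$ on that ball. This proves \eqref{major}.

For \eqref{trace} we integrate by parts in the manner of B\l ocki \cite{Blo}. Put
\[
v=\log\frac{\jp\mu^2}{\jp{10R^2}^2},\qquad \Sigma=-H\jp\tau^{-2}=2\jp\tau^{-6}\,d\bar b\wedge db .
\]
Then $Hv\ge0$ and $0\le-v\lesssim\log R$ on $B$. For $1\le k\le n$, define
\[
I_k=\int_B(-U)^k\,(HU)^{n-k}\wedge(Hv)^{k-1}\wedge\Sigma .
\]
Lemma \ref{green} with $a_1=\jp\tau^{-2}$, $a_2=U$ and $\Xi=(HU)^{n-1}$ gives $I_1\lesssim\int_B\jp\tau^{-2}F$. For $k<n$, use the lemma with
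\[
a_1=-v,\qquad a_2=-(-U)^{k+1},\qquad \Xi=(HU)^{n-k-1}\wedge(Hv)^{k-1}\wedge\Sigma .
\]
Since $Ha_2\le(k+1)(-U)^kHU$, we obtain
\begin{equation}\label{blocki}
I_{k+1}\lesssim(\log R)\,I_k .
\end{equation}
By \eqref{Hlog}, $(Hv)^{n-1}\wedge\Sigma\gtrsim\om_0^n$ where $|\tau|\le1$ and $|\mu|\le1$. Hence, by Jensen's inequality,
\[
\int_{|z|\le R^2}V(0,z)^n\,dz\lesssim\int_{B\cap\{|\tau|\le1,\ |\mu|\le1\}}V_1^n\lesssim I_n\lesssim(\log R)^d\int_B\jp\tau^{-2}F .
\]
Together with \eqref{mass}, this is \eqref{trace}.
\end{proof}

\section{An $L^2$ estimate for forms}

We now add a frequency variable $\xi\in\C^d$. Let $m=2d+1$, and let $\cM$ be the space of points $q=(\zeta,\mu)$ with
\[
\zeta=(t,z)\in\C\times\C^d,\qquad\mu=(b,\nu,\xi)\in\C\times\C^d\times\C^d .
\]
We use the calculus of Section \ref{secH} on $\HH^m$, for coefficients independent of the $d$ components of $\zeta$ paired with $\xi$. Integrals are taken over $\cM$. Functions on $\HH^n$ are regarded as functions on $\cM$ independent of $\xi$. Put
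\[
G=|\tau|^{-2}=\frac1{|t|^2+|b|^2},
\]
so that $HG=0$ for $\tau\ne0$.

\subsection{Twisted and rotated differentials}

For a holomorphic polynomial $W(\mu)$, define
\[
D_W=D-\tfrac i2\,\overline{dW}\wedge,\qquad D'_W=D'-\tfrac i2\,dW\wedge .
\]
The forms $dW$ and $\overline{dW}$ are annihilated by $D$ and $D'$. So $D_W$ and $D'_W$ have square zero and anticommute. Also,
\begin{equation}\label{JD}
JD_WJ^{-1}=D'_{-W},\qquad JD'_WJ^{-1}=-D_{-W}.
\end{equation}
On $\{\tau\ne0\}$ we mix the two operators by setting
\[
\cD_W=G\,(\bar t\,D_W-\bar b\,D'_W),\qquad\cD'_W=G\,(b\,D_W+t\,D'_W).
\]
This is the Kelvin transform mentioned in the introduction; it lets us treat the initial slice $\tau=0$ as if it were at infinity. We drop the subscript when $W=0$. The new operators also satisfy \eqref{JD}, as well as the Leibniz rule
\[
\cD_{W_1+W_2}(\gamma_1\wedge\gamma_2)=\cD_{W_1}\gamma_1\wedge\gamma_2+(-1)^{\deg\gamma_1}\gamma_1\wedge\cD_{W_2}\gamma_2
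\]
and its analogue for $\cD'$.

\begin{lemma}\label{algebra}
The following hold on $\{\tau\neq0\}$.
\begin{enumerate}
\item $\cD_W^2=(\cD'_W)^2=\cD_W\cD'_W+\cD'_W\cD_W=0$.
\item For a function $a$, we have $\cD\cD'a=H(Ga)$ and $\cD a\wedge\cD'a=G\,Da\wedge D'a$.
\item $\int G\,\cD\gamma=\int G\,\cD'\gamma=0$ for compactly supported $\gamma$ of degree $2m-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{defD}, we have $D\bar t=-D'\bar b=d\bar b$ and $Db=D't=db$, while $Dt$, $D\bar b$, $D'\bar t$ and $D'b$ vanish. It follows that $(\bar tD-\bar bD')G=-G\,d\bar b$, and then that
\[
\cD(G\bar t)=\cD(G\bar b)=0,\qquad\cD(Gt)=DG,\qquad\cD(Gb)=-D'G .
\]
Applying $J$ gives
\[
\cD'(Gt)=\cD'(Gb)=0,\qquad\cD'(G\bar t)=D'G,\qquad\cD'(G\bar b)=DG .
\]
In the compositions in (1), the terms in which no coefficient is differentiated cancel, because $D_W$ and $D'_W$ have square zero and anticommute. The other terms cancel by these formulas. The formulas also give
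\[
\cD\cD'a=G\,Ha+DG\wedge D'a-D'G\wedge Da=H(Ga),
\]
and the second identity in (2) is immediate. Finally, $D(G^2\bar t)-D'(G^2\bar b)=0$. Hence $G\,\cD\gamma=D(G^2\bar t\,\gamma)-D'(G^2\bar b\,\gamma)$, which integrates to zero. Applying $J$ gives the claim for $\cD'$.
\end{proof}

\subsection{The Akizuki--Nakano inequality}

Let $\Omega\subset\cM\setminus\{\tau=0\}$ be open. Let $\varphi$ be a smooth real function on $\Omega$ with
\[
\om:=\cD\cD'\varphi>0 .
\]
We give forms the Hilbert norm
\[
\|\gamma\|^2=\int_\Omega|\gamma|_\om^2\,e^{-\varphi}\,G\,\frac{\om^m}{m!}.
\]

\begin{lemma}\label{nakano}
Let $P=\cD_W$. For every smooth $k$-form $\gamma$ with compact support in $\Omega$,
\[
\|P\gamma\|^2+\|P^*\gamma\|^2\ge(k-m)\|\gamma\|^2 .
\]
\end{lemma}

\begin{proof}
Let $L$ be multiplication by $\om$, and let $\Lambda$ be its pointwise adjoint. As usual, $[L,\Lambda]=k-m$ on $k$-forms. Put $Q=e^{\varphi}\cD'_We^{-\varphi}$. Since $\cD\om=\cD'\om=0$, both $P$ and $Q$ commute with $L$. By Lemma \ref{algebra}(1), $PQ+QP=-L$. We claim that
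\begin{equation}\label{kahler}
P^*=[\Lambda,Q],\qquad Q^*=-[\Lambda,P].
\end{equation}
Granting this, we get
\[
(PP^*+P^*P)-(QQ^*+Q^*Q)=[\Lambda,PQ+QP]=[L,\Lambda]=k-m,
\]
and the lemma follows.

To prove \eqref{kahler}, let $*$ be the antilinear map with $\gamma_1\wedge*\gamma_2=\langle\gamma_1,\gamma_2\rangle_\om\,\om^m/m!$. Let $E=e^Le^{-\Lambda}e^L$. Write $\om=\sum e_l\wedge Je_l$ at a point. On the algebra generated by a single pair $e_l,Je_l$, the corresponding map $E$ acts by
\[
1\mapsto e_l\wedge Je_l,\qquad e_l\wedge Je_l\mapsto-1,\qquad e_l\mapsto e_l,\qquad Je_l\mapsto Je_l .
\]
The full map $E$ is the tensor product of these. Comparing on monomials, we find $*=(-1)^{k(k-1)/2}JE$ on $k$-forms. Now use Lemma \ref{algebra}(3), the Leibniz rule and \eqref{JD}. Up to signs depending only on the degree,
\[
P^*=\pm*^{-1}e^{\varphi}\cD_{-W}e^{-\varphi}*=\pm E^{-1}QE,\qquad Q^*=\pm*^{-1}\cD'_{-W}*=\pm E^{-1}PE .
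\]

The Lie algebra $\mathfrak{sl}_2$ generated by $L$ and $\Lambda$ acts on operators by commutators. Let $X$ be $P$ or $Q$. It commutes with $L$ and raises the degree by one, so it is a highest weight vector of weight one. It is killed by a power of $\operatorname{ad}\Lambda$, since the degrees are bounded. So $X$ and $[\Lambda,X]$ span the standard two-dimensional representation, in which $E^{-1}XE=[\Lambda,X]$. This proves \eqref{kahler} up to signs depending only on the degree.

To find the signs, commute both sides with a real function $a$, and put $e=\cD a$. Then $\cD'a=Je$, and
\[
[P^*,a]=-(e\wedge)^*=[\Lambda,Je\wedge],\qquad[Q^*,a]=-(Je\wedge)^*=-[\Lambda,e\wedge].
\]
Here the second equality in each chain is checked in a basis in which $e$ is a multiple of $e_1$. So the signs are as stated in \eqref{kahler}.
\end{proof}

\subsection{A duality inequality}

\begin{proposition}\label{duality}
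Suppose that there is a smooth real function $\lambda$ on $\Omega$, with compact sublevel sets, such that $|\cD\lambda|_\om$ is bounded. Let $0<\kappa<1$, and let $\psi$ be a smooth real function with $|\cD\psi|_\om\le1-\kappa$. Put
\[
\|\gamma\|_\pm^2=\int_\Omega|\gamma|_\om^2\,e^{\pm(\varphi-2\psi)}\,G\,\frac{\om^m}{m!}.
\]
If $\Psi$ and $\sigma$ are smooth forms of degrees $m-1$ and $m+1$ with compact support in $\Omega$, then
\[
\Big|\int G\,\Psi\wedge\sigma\Big|\le\kappa^{-1}\|\cD_W\Psi\|_+\|\sigma\|_-+\kappa^{-2}\big(\|\cD_W\Psi\|_++\|\Psi\|_+\big)\|\cD_{-W}\sigma\|_- .
\]
\end{proposition}

\begin{proof}
We may assume that $\psi$ is bounded, by composing it with a bounded smooth $1$-Lipschitz function which is the identity on a large interval. Let $P$ be the maximal closed extension of $\cD_{-W}$ for the norm $\|\cdot\|$.

We follow the usual $L^2$ method \cite[Chapter VIII]{Dem}. The cutoffs $\theta(\lambda/j)$, $j\to\infty$, have commutators of size $O(1/j)$ with $P$ and $P^*$. Together with Friedrichs' lemma, this shows that test forms are dense in $\operatorname{Dom}P\cap\operatorname{Dom}P^*$ for the graph norm. So Lemma \ref{nakano}, with $-W$ in place of $W$, holds on that space.

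Let $\gamma\in\ker P$ have degree at least $m+1$. If $\gamma_1\in\operatorname{Dom}P^*$ has the same degree and $\gamma_2$ is its projection to $\ker P$, then $P^*\gamma_2=P^*\gamma_1$. Hence
\[
|(\gamma,\gamma_1)|=|(\gamma,\gamma_2)|\le\|\gamma\|\,\|P^*\gamma_1\| .
\]
By the Hahn--Banach theorem, $P\eta=\gamma$ has a solution with $\|\eta\|\le\|\gamma\|$. In particular, the solution orthogonal to $\ker P$ obeys this bound.

Following \cite{BC}, let $\eta$ be instead the solution that minimizes $\|e^{\psi/2}\eta\|$. Then $e^\psi\eta$ is orthogonal to $\ker P$, and $P(e^\psi\eta)=e^\psi(\gamma+\cD\psi\wedge\eta)$. Therefore
\[
\|e^\psi\eta\|\le\|e^\psi\gamma\|+(1-\kappa)\|e^\psi\eta\|,\qquad\text{that is,}\qquad\|\eta\|_-\le\kappa^{-1}\|\gamma\|_- .
\]

We apply this twice. First we find $\sigma_1$ with $P\sigma_1=P\sigma$ and $\|\sigma_1\|_-\le\kappa^{-1}\|P\sigma\|_-$. Then we find $\eta$ with $P\eta=\sigma-\sigma_1$ and $\|\eta\|_-\le\kappa^{-1}\|\sigma-\sigma_1\|_-$. By Lemma \ref{algebra}(3),
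\[
\int G\,\Psi\wedge\sigma=\int G\,\Psi\wedge\sigma_1\pm\int G\,\cD_W\Psi\wedge\eta .
\]
The proposition follows from Cauchy--Schwarz.
\end{proof}

\section{A proof of the weighted inequality}

In this section we prove Theorem \ref{thmweighted}. Normalize $V$ by $V(0)=1$, so that $R^{-C}\le V\le R^C$ by \eqref{temper}. Let $h$ be a smooth function with compact support in the interior of $Q_R$, and assume that
\begin{equation}\label{normal}
\int|f(z)|^2\,V(0,z)\,dz=1,\qquad\int|h(t,z)|^2\,\frac{|t|^2}{V(t,z)}\,dt\,dz=1 .
\end{equation}
By duality, it suffices to show that
\begin{equation}\label{goal}
\Big|\int T_tf(z)\,\overline{h(t,z)}\,dt\,dz\Big|\lesssim(\log R)^C .
\end{equation}

\subsection{Lifting functions to closed forms}

We take
\[
W(\mu)=b\,\phi(\xi)+\nu\cdot\xi .
\]
Let $\Theta(\xi,k)=\int_0^1\nabla\phi(\xi+s(k-\xi))\,ds$. For each $k\in\C^d$, define holomorphic functions of $\mu$ by
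\[
y=k-\xi,\qquad y'=\nu+b\,\Theta(\xi,k).
\]
They are chosen so that
\begin{equation}\label{split}
b\,\phi(k)+\nu\cdot k-W=y\cdot y'.
\end{equation}
Put $\gamma^1_l=dy_l-i\,d\bar y'_l$ and $\gamma_l^2=dy'_l-i\,d\bar y_l$. We define a form of degree $2d=m-1$ by
\[
\gamma_k=e^{-(|y|^2+|y'|^2)/2}\bigwedge_{l=1}^d\gamma_l^1\wedge\gamma_l^2 .
\]
Fix a smooth function $\rho_0(b)$ supported in $|b|\le1$ with integral one.

\begin{lemma}\label{gauss}
Let $k\in\C^d$.
\begin{enumerate}
\item The form $e^{i\re(z\cdot k+t\phi(k))}\gamma_k$ is annihilated by $D_W$ and $D'_W$.
\item The integral of $\rho_0(b)\,d\bar b\wedge db\wedge\gamma_k\wedge J\gamma_k$ over $\mu\in\C^m$ is $c_d=(-4\pi^2)^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\partial$ and $\bar\partial$ be the Dolbeault operators in $\mu$. By \eqref{defD} and \eqref{split}, assertion (1) says that $\gamma_k$ is annihilated by $\partial+\frac i2\overline{d(y\cdot y')}\wedge$ and by $-\bar\partial+\frac i2d(y\cdot y')\wedge$. The forms $\gamma^1_l$ and $\gamma_l^2$ are closed for both $\partial$ and $\bar\partial$. So these two operators act on $\gamma_k$ as exterior multiplication by
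\[
-\frac12\sum_l\big(\bar y_l\gamma_l^1+\bar y'_l\gamma_l^2\big)\qquad\text{and}\qquad\frac i2\sum_l\big(y_l\gamma_l^2+y'_l\gamma_l^1\big),
\]
respectively. Both products vanish.

For (2), note that $J\gamma_l^1=i(dy'_l+i\,d\bar y_l)$ and $J\gamma_l^2=i(dy_l+i\,d\bar y'_l)$. Hence
\[
\gamma_l^1\wedge\gamma_l^2\wedge J\gamma_l^1\wedge J\gamma_l^2=-4\,d\bar y_l\wedge dy_l\wedge d\bar y'_l\wedge dy'_l .
\]
The map $\mu\mapsto(b,y,y')$ is a polynomial automorphism of $\C^m$ with Jacobian $\pm1$. What remains is a Gaussian integral.
\end{proof}

Let $\widetilde\chi\in C_c^\infty(\C^d)$ equal $1$ on the support of $\chi$. Write $\widehat h(t,k)$ for the Fourier transform of $h$ in $z$. Define
\begin{align*}
\Psi&=(2\pi)^{-2d}\int e^{i\re(z\cdot k+t\phi(k))}\chi(k)\widehat f(k)\,\gamma_k\,dk,\\
\Gamma&=(2\pi)^{-2d}\int e^{i\re(z\cdot k)}\,\widetilde\chi(k)\widehat h(t,k)\,\gamma_k\,dk,\\
\sigma&=|\tau|^2\rho_0(b)\,d\bar b\wedge db\wedge J\Gamma .
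\end{align*}
By Lemma \ref{gauss}(1), $\Psi$ is annihilated by $D_W$ and $D'_W$. The form $\sigma$ is a superposition of the forms
\[
a_k(t,b)\,d\bar b\wedge db\wedge J\big(e^{i\re(z\cdot k+t\phi(k))}\gamma_k\big)
\]
with scalar coefficients $a_k$. The factor $a_k\,d\bar b\wedge db$ is annihilated by $D$ and $D'$. So by \eqref{JD}, $\sigma$ is annihilated by $D_{-W}$ and $D'_{-W}$. In particular,
\begin{equation}\label{closed}
\cD_W\Psi=0,\qquad\cD_{-W}\sigma=0 .
\end{equation}
Plancherel's theorem in $z$ and Lemma \ref{gauss}(2) give
\begin{equation}\label{pairing}
\int G\,\Psi\wedge\sigma=c_d\int T_tf(z)\,\overline{h(t,z)}\,dt\,dz .
\end{equation}

We next bound these forms pointwise. For $k$ in a fixed compact set, $|\xi|\le|y|+C$ and $|\nu|\le|y'|+C|b|\jp\xi^C$. The forms $\gamma^1_l,\gamma^2_l$ have size $O(\jp b\jp\xi^C)$. Each derivative in $k$ of $e^{i\re(t\phi(k))}\gamma_k$ costs a factor $\jp\tau$, times powers of $\jp\xi$, $\jp y$ and $\jp{y'}$ which the Gaussian absorbs. Integration by parts in $k$ therefore gives
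\begin{align}
|\Psi(q)|&\lesssim\jp\tau^{2d}\jp\xi^{-M}\int|f(z')|\Big(1+\frac{|z-z'|+|\nu|}{\jp\tau}\Big)^{-M}dz',\label{Psibound}\\
|\sigma(q)|&\lesssim|t|^2\,\mathbf 1_{|b|\le1}\,\jp\mu^{-M}\int|h(t,z')|\jp{z-z'}^{-M}dz'.\label{sigmabound}
\end{align}

\subsection{The metric}

Let $\Omega=\{q\in\cM:|q|<R^2,\ \tau\ne0\}$. For a smooth function $a>0$ on $\Omega$, put $\ell(a)=-\log(a/G)$. By Lemma \ref{algebra}(2),
\begin{equation}\label{ell}
\cD\cD'\ell(a)=-G\,\frac{Ha}a+\cD\ell(a)\wedge J\cD\ell(a).
\end{equation}
If $Ha\le0$, both terms on the right are nonnegative. We apply this to $V$ and to
\[
a_1=\log\frac{3R^4}{\jp\mu^2},\qquad a_2=R^4-|q|^2 .
\]
With $\kappa=1/\log R$, we choose
\[
\varphi=\ell(V)+\kappa\,\ell(a_1)+\kappa\,\ell(a_2)-\frac{|\tau|^2}{R^2},\qquad\psi=(1-\kappa)\,\ell(V).
\]
The last term of $\varphi$ does not affect $\om=\cD\cD'\varphi$, because $\cD\cD'|\tau|^2=H1=0$. Its purpose is to make large times negligible.

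By \eqref{ell} and \eqref{Hlog}, $\om>0$. By \eqref{ell} and \eqref{grad},
\[
|\cD\psi|_\om\le1-\kappa,\qquad|\cD\ell(a_2)|_\om\le\kappa^{-1/2}.
\]
The function $\ell(a_2)$ has compact sublevel sets in $\Omega$. So Proposition \ref{duality} applies.

Consider the compact set $\cK=\{|q|\le R^2/2,\ |\tau|\ge1\}$. On $\cK$, the functions $\ell(V)$, $\ell(a_1)$ and $\ell(a_2)$ are $O(\log R)$. Hence
\[
e^{\varphi-2\psi}\sim\frac VG\,e^{-|\tau|^2/R^2}.
\]
Also, \eqref{ell}, \eqref{Hlog} and \eqref{temper} show that on $\cK$
\[
(\log R)^{-2}\jp\mu^{-4}\,G\,\om_0\lesssim\om\lesssim G\,\om_0 .
\]
By \eqref{compare}, a $k$-form $\gamma$ supported in $\cK$ therefore satisfies
\begin{align}
\|\gamma\|_+^2&\lesssim(\log R)^C\int\jp\mu^{8m}\,G^{m-k}\,|\gamma|^2\,V\,e^{-|\tau|^2/R^2}\,dq,\label{plus}\\
\|\gamma\|_-^2&\lesssim(\log R)^C\int\jp\mu^{8m}\,G^{m-k+2}\,|\gamma|^2\,V^{-1}e^{|\tau|^2/R^2}\,dq.\label{minus}
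\end{align}

\subsection{End of the proof}

Let $\theta_0(\tau)$ be a smooth function which vanishes for $|\tau|\le1$ and equals $1$ for $|\tau|\ge2$. Let $\theta_1(q)$ be a smooth cutoff to $|q|\le R^2/2$ which equals $1$ for $|q|\le R^2/4$. Both have bounded gradient. Put
\[
\Psi_0=\theta_0\theta_1\Psi,\qquad\sigma_0=\theta_1\sigma .
\]
These forms are supported in $\cK$. By \eqref{closed},
\[
\cD_W\Psi_0=\cD(\theta_0\theta_1)\wedge\Psi,\qquad\cD_{-W}\sigma_0=\cD\theta_1\wedge\sigma .
\]
Note also that $|\cD a|\lesssim G^{1/2}|\nabla a|$ for any function $a$.

\smallskip

\emph{The error terms.} By \eqref{normal}, the $L^1$ and $L^2$ norms of $f$ and $h$ are at most $R^C$. So \eqref{Psibound} gives $|\Psi|\le R^C$ for $|\tau|\le R^2$. On the support of $\sigma$ we have $2\le|\tau|\le2R$. By \eqref{sigmabound}, the $L^1$ and $L^2$ norms of $\sigma$ on $\{|q|\ge R^2/4\}$ are $\rap(R)$. Consequently
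\begin{equation}\label{errors}
\begin{gathered}
\|\Psi_0\|_+\le R^C,\qquad\|\cD_{-W}\sigma_0\|_-=\rap(R),\\
\int G\,\Psi_0\wedge\sigma_0=\int G\,\Psi\wedge\sigma+\rap(R).
\end{gathered}
\end{equation}

\emph{The norm of $\sigma_0$.} We use \eqref{minus} with $k=m+1$, then \eqref{sigmabound} and Cauchy--Schwarz. By \eqref{temper}, we may replace $V(q)$ by $V(t,z')$ at the cost of powers of $\jp\mu$ and $\jp{z-z'}$, which the rapid decay absorbs. This gives
\begin{equation}\label{normsigma}
\|\sigma_0\|_-^2\lesssim(\log R)^C\int|h(t,z')|^2\,\frac{|t|^2}{V(t,z')}\,dt\,dz'=(\log R)^C .
\end{equation}

\emph{The norm of $\cD_W\Psi_0$.} This form has degree $m$, so \eqref{plus} gives
\[
\|\cD_W\Psi_0\|_+^2\lesssim(\log R)^C\int_{\cK}\jp\mu^{8m}\,G\,|\nabla(\theta_0\theta_1)|^2\,|\Psi|^2\,V\,e^{-|\tau|^2/R^2}\,dq .
\]
On the support of $\nabla\theta_1$ we have $|q|\geq R^2/4$. If $|\tau|\ge R^{3/2}$ there, the exponential is at most $e^{-R}$. If not, then $|z|+|\nu|+|\xi|\gtrsim R^2$, and $|\Psi|=\rap(R)$ by \eqref{Psibound}. So this part is $\rap(R)$.

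On the support of $\nabla\theta_0$ we have $1\le|\tau|\le2$, and \eqref{Psibound} reads
\[
|\Psi(q)|\lesssim\jp\mu^{-M}\int|f(z')|\jp{z-z'}^{-M}dz'.
\]
Using Cauchy--Schwarz and \eqref{temper} as before, we obtain
\begin{equation}\label{normPsi}
\|\cD_W\Psi_0\|_+^2\lesssim(\log R)^C\int|f(z')|^2\,V(0,z')\,dz'+\rap(R)\lesssim(\log R)^C .
\end{equation}

Now apply Proposition \ref{duality} to $\Psi_0$ and $\sigma_0$. By \eqref{errors}, \eqref{normsigma} and \eqref{normPsi}, we have $|\int G\,\Psi\wedge\sigma|\lesssim(\log R)^C$. In view of \eqref{pairing}, this is \eqref{goal}. The proof of Theorem \ref{thmweighted} is complete, and Theorems \ref{thmmain} and \ref{thmfrac} follow.

\section{Appendix: A square function estimate}

Theorem \ref{thmweighted} also applies to weights that do not depend on time. This gives an estimate of the type of Stein's square function conjecture for the level sets of an arbitrary smooth function.

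\begin{theorem}
Let $d\ge2$ and $p=\frac{2d}{d-1}$. For $\phi$ and $\chi$ as in Theorem \ref{thmmain},
\[
\Big\|\Big(\int_0^R|S_tg|^2\,dt\Big)^{1/2}\Big\|_{L^p(\R^d)}\le C_{\phi,\chi,\e}\,R^{\frac12+\e}\|g\|_{L^p(\R^d)} .
\]
\end{theorem}

\begin{proof}
Let $w(z)\ge0$ be supported in $|z|\le R^{3/2}$, with $\|w\|_{L^d(\C^d)}=1$. Repeat the construction of Section 3 in $\HH^d$, with $d$ in place of $n$ and with
\[
I_k=\int_B(-U)^k(HU)^{d-k}\wedge(Hv)^k,\qquad0\le k\le d .
\]
Then $I_0\lesssim1$, and the proof of \eqref{blocki} gives $I_d\lesssim(\log R)^d$. Regard $-U$ as a function on $\HH^n$ independent of $\tau$, and convolve it with $\rho$. We obtain an $R$-weight $V$, independent of $t$, such that
\[
V(t,z)\gtrsim\int_{|z'-z|\le1}w(z')\,dz',\qquad\int_{|z|\le R^2}V(0,z)^d\,dz\lesssim(\log R)^d .
\]
Since $\frac2p+\frac1d=1$, the proof of Proposition \ref{propcx} now yields
\[
\Big\|\Big(\int_{|t|\le R}|T_tf|^2\,dt\Big)^{1/2}\Big\|_{L^p(\C^d)}\lesssim R(\log R)^C\|f\|_{L^p(\C^d)} .
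\]
The passage from $T_t$ to $S_t$ in Section \ref{secred} applies to this mixed norm as well. It uses only Fatou's lemma and convolution with kernels that have an integrable majorant independent of $t$.
\end{proof}

\end{document}
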